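\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\Af}{\mathbf{A}_f}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\h}{\mathfrak{h}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\MT}{MT}
\DeclareMathOperator{\Hdg}{Hdg}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Herm}{Herm}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
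\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\title[Hodge groups and uniformization]
{Hodge groups of abelian varieties and non-archimedean uniformization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

We compute the Hodge group of an abelian variety $A$ over a subfield of
$\C$ from its non-archimedean uniformization at a discrete valuation.
The uniformization is given by a $1$-motive $M$ which has the same Tate
modules as $A$. We prove that \emph{$A$ and $M$ have the same Hodge
classes}, and that \emph{the Mumford--Tate group of $A$ is the smallest
reductive group containing the Mumford--Tate group of $M$} (Theorem
\ref{main}). Nothing is assumed about the type of the reduction or about
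the residue field.

When the reduction is purely multiplicative, $A$ is the quotient of a
torus by a lattice $Y$, and the result becomes a formula. The
multiplicative periods of $A$ generate a Jordan algebra
$J\subseteq\End(Y\otimes\Q)$, and the Lie algebra of the Hodge group is
the Tits--Kantor--Koecher algebra of $J$, acting on $(Y\otimes\Q)^2$
(Theorem \ref{formula}). Conversely, every unital Jordan algebra of
operators which are self-adjoint for a positive definite rational form
gives the Hodge group of such an abelian variety, over a number field and
in any prescribed positive residue characteristic (Theorem \ref{converse}). This solves
Drinfeld's problem, recorded in \cite{SZ}, of describing the Hodge groups
of abelian varieties with purely multiplicative reduction.

Silverberg and Zarhin \cite{SZ} proved that these groups are semisimple;
that is a special case of Corollary \ref{center}. The closest later work
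is that of Madapusi Pera \cite{MP}. For purely multiplicative reduction
over a number field, his Theorem 4 says that a certain unipotent subgroup
of the Mumford--Tate group is rational with respect to $Y$, a property of
the kind studied by Andr\'e in \cite{AnB}. More generally, over $p$-adic
fields his description of the boundary of Shimura varieties gives in
substance one half of Theorem \ref{main}, that Hodge classes of $A$ are
Hodge classes of $M$. Those results start from the Mumford--Tate group and
constrain the periods, while ours recover the group from the periods. For
endomorphisms the comparison goes back to Gerritzen \cite{Ge}.

Our proof uses neither \cite{MP} nor $p$-adic Hodge theory. We replace the
uniformizer in the periods by a variable. Multiplying the uniformizer by
suitable roots of unity produces Hecke translates of $A$, and a non-zero
bounded power series has only finitely many zeros. So the whole family
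lies on the Shimura variety of $A$, and the family can be studied over
$\C$. Roots of unity play a similar part in Serre--Tate coordinates in
\cite{Mo}. For Mumford--Tate groups of complex degenerations, see
\cite{KP}.

In \S\ref{classes} we give two applications to purely multiplicative
reduction. Over a $p$-adic field, the Hodge classes are exactly the local
Tate classes with rational leading term (Theorem \ref{tate}). With a
theorem of Markman, we obtain the Hodge conjecture when the simple factors
have dimension at most $7$ (Theorem \ref{hc}). We do not prove the
Mumford--Tate conjecture for purely multiplicative reduction; Corollary
\ref{mtc} only reduces it to a rationality statement.

\section{Definitions, notation, and lemmas}

Let $M=[u:Y\to E]$ be a $1$-motive over an algebraically closed field of
characteristic zero (\S10 of \cite{DeH}). Thus $Y$ is a lattice and $E$ is
an extension of an abelian variety $B$ by a torus $T$. We write $E$
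multiplicatively, and let $X_*(T)$ be the cocharacter group of $T$. The
Tate modules of $M$ are the inverse limits of the groups
$$M[n]=\{(y,x)\in Y\times E: u(y)=x^n\}/\{(ny,u(y)):y\in Y\}.$$
Over $\C$, let
$$L=H_1(M,\Z)=\{(y,\xi)\in Y\times\Lie E: u(y)=\exp\xi\},\qquad
V=L\otimes\Q.$$
The map $(y,\xi)\mapsto(y,\exp(\xi/n))$ identifies $L/nL$ with $M[n]$. The
space $V$ has a mixed Hodge structure, with $W_{-2}=H_1(T,\Q)$,
$W_{-1}=H_1(E,\Q)$, $W_0=V$, and $F^0=\ker(V_\C\to\Lie E)$. We trivialize
Tate twists by $2\pi i$.

\begin{defn}
The \emph{Hodge classes} of $M$ are the elements of the $\Q$-vector spaces
$$\Hdg^r(M)=V^{\otimes2r}\cap W_{-2r}\cap F^{-r}\qquad(r\ge0).$$
The \emph{Mumford--Tate group} $\MT(M)\subseteq\GL(V)$ is the Tannakian
group of the mixed Hodge structure $V$. The \emph{Hodge group} $H(A)$ of
an abelian variety $A$ is the identity component of $\MT(A)\cap\SL(V)$.
\end{defn}

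For an abelian variety, the spaces $\Hdg^r$ account for the Hodge classes
on all its powers. We recall some standard properties of $P=\MT(M)$ (see
\cite{AnM}, and \S3 of \cite{DeA}). It is connected, and a subspace of a
sum of tensor spaces on $V$ is $P$-stable if and only if it is a mixed
Hodge substructure. The quotient of $P$ by its unipotent radical is the
Mumford--Tate group of $\gr^WV$. Lifting the weight cocharacter of that
quotient, we obtain $w:\Gm\to P$ over $\Q$ and a splitting
$V=V_0\oplus V_{-1}\oplus V_{-2}$ of $W$, with $w(x)$ acting on $V_j$ by
$x^j$. A polarization gives an alternating form $\psi$ with
$P\subseteq\GSp(V,\psi)$. If $\nu$ is the multiplier, $\Hdg^r(M)$ consists
of the tensors on which $P$ acts by $\nu^r$. If $M$ is an abelian variety,
then $P$ is reductive, $P$ is the largest subgroup of $\GSp(V,\psi)$
acting by $\nu^r$ on $\Hdg^r(M)$ for all $r$, and $\psi^{\otimes 2r}$ is
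definite on $\Hdg^r(M)$.

The next statement holds because Hodge classes on $1$-motives are absolute
Hodge classes.

\begin{thm}[Deligne \cite{DeA}, Brylinski \cite{Br}; see also \cite{Jo}]
\label{absolute}
If $M$ is a $1$-motive over a finitely generated subfield $F_0$ of $\C$,
and $\ell$ is a prime number, then an open subgroup of
$\Gal(\bar F_0/F_0)$ acts on $V\otimes\Q_\ell$ through $\MT(M)(\Q_\ell)$.
\end{thm}

Suppose $L$ is a lattice with a perfect alternating form $\psi$. For
$n\ge3$, let $\cS_n$ be the quasi-projective moduli scheme over $\Q$ of
principally polarized abelian varieties $A'$ with a group isomorphism
$L/nL\to A'[n]$. A complex structure $h$ on $L\otimes\R$ which is polarized
by $\psi$ gives an abelian variety $(L\otimes\R)/L$ with an evident level
structure, and so a point $[h]_n\in\cS_n(\C)$.

\begin{thm}[see \S1 of \cite{DeS}]
\label{closed}
Let $G$ be the Mumford--Tate group of such an $h$, and let $X^+$ be the
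conjugacy class of $h$ under the identity component of $G(\R)$.
\begin{enumerate}
\item[(i)] The set $\{[h']_n:h'\in X^+\}$ is Zariski closed in $\cS_n(\C)$.
\item[(ii)] There is a Zariski closed subset of $\cS_n(\C)$, all of whose
points have Mumford--Tate group of dimension at most $\dim G$, which
contains every point whose underlying polarized abelian variety is given
by $h$, $\psi$ and a lattice $\gamma L$ with
$\gamma\in(G\cap\Sp)(\Af)$.
\end{enumerate}
\end{thm}

Both parts hold because a morphism of Shimura varieties induced by an
embedding of Shimura data is algebraic and finite. In (ii) one takes all
points lying over the image of the Shimura variety of $G$ in the coarse
moduli space.

From now on, $k$ is a field of characteristic zero, complete for a
discrete valuation $v$, with ring of integers $\cO$ and uniformizer
$\varpi$, and $A$ is an abelian variety over $k$. After a finite extension
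of $k$ we may suppose that $A$ has semistable reduction with split toric
part. Then $A^{\mathrm{an}}=E^{\mathrm{an}}/u(Y)$, where $E$ is an
extension of an abelian scheme $B$ by a split torus $T$ over $\cO$, and
$u:Y\to E(k)$ is a lattice (\cite{BL}, \cite{Ra}). We call $M=[u:Y\to E]$
the \emph{Raynaud $1$-motive} of $A$. It is functorial in $A$, and the
uniformization identifies $M[n]$ with $A[n]$ for every $n$. The reduction
is purely multiplicative if and only if $B=0$.

Fix a countable algebraically closed subfield $\Omega$ of $\bar k$ which
contains $\varpi$ and over which $A$ and $M$ are defined, and fix an
embedding $\Omega\hookrightarrow\C$. The Hodge structures of $A$, $B$ and
$M$ are taken with respect to this embedding. If $A$ is given over a
subfield $F$ of $\C$ and $k$ is a finite extension of a completion of $F$,
we choose $\Omega$ to contain a finitely generated field of definition
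$F_0\subseteq F$ of $A$, and we choose the embedding to extend
$F_0\subseteq\C$. Then $H(A)$ is the usual Hodge group. We keep the
notation $L$, $V$, $P$, $w$ for the $1$-motive $M$, and write
$$\kappa:L\otimes\hat\Z\longrightarrow H_1(A,\Z)\otimes\hat\Z$$
for the isomorphism of Tate modules given by the uniformization.

Since $E(k)/E(\cO)=X_*(T)$, there is a unique homomorphism
$b:Y\to X_*(T)$ such that $u(y)\in b(y)(\varpi)E(\cO)$ for all $y$. It is
an isogeny of lattices, and a polarization of $A$ turns it into a positive
definite symmetric form on $Y$. Put
$$u_t(y)=u(y)\cdot b(y)(t/\varpi),\qquad M_t=[u_t:Y\to E].$$
Then $M_\varpi=M$, and $M_1$ is a $1$-motive over $\cO$. By the symmetry of
$b$, a polarization of $M$ polarizes every $M_t$. We need the following
case of Mumford's construction.

\begin{thm}
\label{mumford}
Suppose $A$ is principally polarized. Over each of the rings
$\cO[[t]][1/t]$ and $\Omega((t))$ there is a principally polarized abelian
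scheme $\cA=E/u_t(Y)$, with isomorphisms $M_t[n]\cong\cA[n]$ for all $n$.
The following identifications hold, compatibly with the polarizations and
with these isomorphisms.
\begin{enumerate}
\item[(i)] The two abelian schemes become isomorphic over $\bar k((t))$.
\item[(ii)] If $t_0\in\bar k$ and $0<|t_0|<1$, the fiber of the first at
$t=t_0$ is the rigid analytic quotient $E^{\mathrm{an}}/u_{t_0}(Y)$.
\item[(iii)] For small $t\in\C^\times$, the quotients $E(\C)/u_t(Y)$ form a
family of principally polarized abelian varieties. It is meromorphic at
$t=0$, and its Laurent expansion is the base change of the second abelian
scheme to $\C((t))$.
\end{enumerate}
\end{thm}

The construction and the description of the torsion are in \cite{Mu} and
Chapter III of \cite{FC}. Parts (i) and (ii) express its compatibility
with base change and with rigid uniformization \cite{BL}. Part (iii) is
its compatibility with the complex analytic construction, for which see
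\cite{La}.

Define $N\in\End(L)$ by $N(y,\xi)=(0,2\pi i\,b(y))$. It kills $W_{-1}$ and
maps $V_0$ isomorphically onto $V_{-2}$. Let $N'\in\End(V)$ be the inverse
isomorphism $V_{-2}\to V_0$, extended by zero on $V_0\oplus V_{-1}$. If
$Y\neq0$, then $N$ and $N'$ generate a copy of $\mathfrak{sl}_2$, in which
$[N',N]$ acts on $V_j$ by $j+1$.

\begin{lem}
\label{inertia}
We have $N\in\Lie P$. If $\ell$ is a prime number which is invertible in
$\cO$, then $\kappa N\kappa^{-1}\in\Lie\MT(A)\otimes\Q_\ell$.
\end{lem}

\begin{proof}
The group schemes $M_1[\ell^j]$ are finite \'etale over $\cO$. Hence an
element $\sigma$ of the inertia group acts on $L\otimes\Z_\ell$ by
$1+t_\ell(\sigma)N$, where the surjective character $t_\ell$, with values
in $\Z_\ell(1)=\Z_\ell$, gives the action on the $\ell$-power roots of
$\varpi$. Choose models of $A$ and $M$ over a finitely generated field
$F_0\subseteq\Omega$. An open subgroup of $\Gal(\bar k/k)$ fixes $F_0$ and
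acts on the Tate modules through $\Gal(\bar F_0/F_0)$. Now apply Theorem
\ref{absolute} to $M$ and to $A$, and take logarithms.
\end{proof}

\begin{lem}
\label{opposite}
The Lie algebra of any reductive $\Q$-subgroup of $\GL(V)$ containing $P$
contains $N'$.
\end{lem}

\begin{proof}
Call the Lie algebra $\mathfrak r$. It contains $N$ by Lemma
\ref{inertia}. By the Jacobson--Morozov theorem, there is
$x\in\mathfrak r$ with $[N,[N,x]]=-2N$. Since $N^2=0$, this means that
$NxN=N$. The component $x_2$ of $x$ of weight $2$ under $w$ lies in
$\mathfrak r$ and satisfies $Nx_2N=N$. It maps $V_{-2}$ to $V_0$ and kills
$V_0\oplus V_{-1}$, so $x_2=N'$.
\end{proof}

\section{Hodge classes of an abelian variety and of its $1$-motive}

Until Theorem \ref{main}, suppose that $A$ is principally polarized and
that $Y\ne0$. Let $\psi$ be the resulting perfect form on $L$.

We begin with the complex family. If $t=\varpi e^{2\pi iz}$, the map
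\begin{equation}
\label{marking}
(y,\xi)\longmapsto(y,\xi+2\pi iz\,b(y))
\end{equation}
identifies $L$ with $H_1(M_t,\Z)$, and the Hodge filtration of $M_t$
becomes $F_z=e^{-zN}F$. For $z$ in a half plane $\operatorname{Im}z\gg0$,
the same lattice and filtration form the first homology of the abelian
variety $E(\C)/u_t(Y)$. Let $h_z$ be this pure Hodge structure on $V$. It
is polarized by $\psi$.

A given rational tensor is a Hodge class of $h_z$ either for all $z$ or
for finitely many $z$. Thus, outside a countable set of $z$, the Hodge
classes and the Mumford--Tate group of $h_z$ do not depend on $z$. We call
such $z$ \emph{generic}, and write $G^*$ for their Mumford--Tate group.

\begin{prop}
\label{orbit}
For generic $z$, the Hodge classes of $h_z$ are those of $M$. The group
$G^*$ is generated by $P$ and the one-parameter group $\exp(\Q N')$, as an
algebraic group. It is the smallest reductive $\Q$-subgroup of $\GL(V)$
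containing $P$.
\end{prop}

\begin{proof}
If $\alpha\in\Hdg^r(M)$, then $N\alpha=0$ by Lemma \ref{inertia}, so
$\alpha\in F_z^{-r}$ for all $z$.

Conversely, suppose $\alpha\in V^{\otimes2r}$ is a Hodge class of every
$h_z$. Then the polynomial $e^{zN}\alpha$ takes its values in $F^{-r}$.
Hence all the $N^j\alpha$ lie in $F^{-r}$, and they are all Hodge classes
of $h_z$. If $N\alpha\ne0$, take the largest $j\ge1$ with
$N^j\alpha\ne0$. Then
$$\psi^{\otimes2r}(N^j\alpha,N^j\alpha)
=-\psi^{\otimes2r}(N^{j-1}\alpha,N^{j+1}\alpha)=0,$$
which contradicts definiteness. So $N\alpha=0$. By the representation
theory of $\mathfrak{sl}_2$, the kernel of $N$ on $V^{\otimes2r}$ lies in
$W_{-2r}$. Therefore $\alpha\in\Hdg^r(M)$.

It follows that $P\subseteq G^*$. Let $G'$ be the algebraic group
generated by $P$ and $\exp(\Q N')$. By Lemma \ref{opposite}, $G'$ lies in
every reductive group containing $P$, and in particular in $G^*$. It
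remains to show that $G^*\subseteq G'$.

The group $G'$ contains the copy of $\SL_2$ defined by $N$ and $N'$, whose
diagonal torus is $x\mapsto x\,w(x)$. Hence $G'$ contains the scalars. By
Chevalley's theorem, $G'$ is the stabilizer of a line $D$ in a sum of
tensor spaces. A scalar $x$ acts on $D$ by $x^{-m}$ for some $m$, so $D$
lies in the part of weight $m$ for $h_z$. Since $D$ is $P$-stable, it is a
mixed Hodge substructure for $M$, of some type $(a,a)$, and $w(x)$ acts on
it by $x^{2a}$. Since $\SL_2$ acts trivially on $D$, we have $m=2a$ and
$ND=0$. Thus $D\subseteq F_z^a$, and $D$ is a Hodge substructure for
$h_z$. Therefore $G^*$ stabilizes $D$.
\end{proof}

We next consider the non-archimedean family.

\begin{lem}
\label{hecke}
Suppose $\ell$ is a prime number and $\zeta\in\bar k$ is a root of unity of
$\ell$-power order. Let $A_\zeta$ be the fiber of $\cA$ at $t=\zeta\varpi$.
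There is a quasi-isogeny $A\to A_\zeta$ which respects the polarizations,
identifies the $\ell'$-adic Tate modules for $\ell'\ne\ell$, and identifies
$T_\ell(A_\zeta)$ with $\exp(c\,\kappa N\kappa^{-1})T_\ell(A)$ for some
$c\in\Q_\ell$.
\end{lem}

\begin{proof}
Let $m$ be the order of $\zeta$. The maps $u$ and $u_{\zeta\varpi}$ agree
on $mY$. Therefore $A'=E^{\mathrm{an}}/u(mY)$ has isogenies of
$\ell$-power degree onto both $A$ and $A_\zeta$. The two polarizations
pull back to the same polarization of $A'$, because the two pullbacks lift
to the same homomorphism of the uniformizing semi-abelian varieties.

For $y\in Y$, choose a compatible system $(x_j)$ of $\ell^j$-th roots of
$u(y)$ in $E(\bar k)$, and let $\tilde y\in T_\ell(A)$ be its image. Fix a
compatible system $(\zeta_j)$ of $\ell^j$-th roots of $\zeta$, and let
$\tilde y'\in T_\ell(A_\zeta)$ be the image of $(x_j\cdot b(y)(\zeta_j))$.
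Together with $T_\ell(E)$, the $\tilde y$ span $T_\ell(A)$ and the
$\tilde y'$ span $T_\ell(A_\zeta)$. The system $(\zeta_j^m)$ is an element
$a$ of $\Z_\ell(1)=\Z_\ell$. Suppressing $\kappa$, we have
$m\tilde y'-m\tilde y=aN\tilde y$ in $T_\ell(A')$. Since $N$ kills
$T_\ell(E)$ and $N^2=0$, we may take $c=a/m$.
\end{proof}

To compare the two families, fix $n\ge3$ and an $n$-th root
$\varpi_n\in\Omega$ of $\varpi$, and put $t=s^n$. The map
$$(y,x)\longmapsto(y,x\cdot b(y)(s/\varpi_n))$$
is an isomorphism from $L/nL=M[n]$ onto $M_t[n]$. With this level
structure, $\cA$ defines a point $\eta_n\in\cS_n(\Omega((s)))$. Let
$Z_n\subseteq\cS_n\otimes\Omega$ be its Zariski closure. The fibers in
Theorem \ref{mumford}(ii) give points $\eta_n(s_0)\in\cS_n(\bar k)$, for
$0<|s_0|<1$. The point $\eta_n(\varpi_n)$ is $A$ with the level structure
$\kappa\bmod n$. By (\ref{marking}), the complex fiber at
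$s=\varpi_ne^{2\pi iz/n}$ is $[h_z]_n$.

\begin{lem}
\label{closure}
\begin{enumerate}
\item[(i)] All the points $\eta_n(s_0)$ lie on $Z_n\otimes\bar k$. As $s_0$
runs through any infinite set, they are Zariski dense in it.
\item[(ii)] The Zariski closure of the set of points $[h_z]_n$ is
$Z_n\otimes\C$.
\end{enumerate}
\end{lem}

\begin{proof}
For any extension field $\Omega'$ of $\Omega$, the map
$\Omega'\otimes_\Omega\Omega((s))\to\Omega'((s))$ is injective. So
$Z_n\otimes\Omega'$ is the Zariski closure of $\eta_n$ regarded as an
$\Omega'((s))$-point. Part (ii) now follows from Theorem
\ref{mumford}(iii), since a polynomial vanishes on a meromorphic arc if
and only if it vanishes on the Laurent expansion of the arc.

For (i), let $R\subseteq\bar k((s))$ be the union of the rings
$\cO'[[s]][1/\varpi s]$, where $\cO'$ runs through the rings of integers of
the finite extensions of $k$. By Theorem \ref{mumford}(i), $\eta_n$ comes
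from a morphism $\Spec R\to\cS_n\otimes\bar k$, whose image is therefore a
dense subset of $Z_n\otimes\bar k$. Evaluating at $s_0$ gives
$\eta_n(s_0)$. The inverse image of a proper closed subset of
$Z_n\otimes\bar k$ is contained in the zero set of a non-zero element of
$R$. By the Weierstrass preparation theorem, such an element has only
finitely many zeros $s_0$ with $0<|s_0|<1$.
\end{proof}

\begin{thm}
\label{main}
Suppose $A$ is an abelian variety over a complete discretely valued field
of characteristic zero, and $M$ is its Raynaud $1$-motive. Let
$V=H_1(M,\Q)$.
\begin{enumerate}
\item[(i)] For every $r$, the isomorphism $\kappa$ of Tate modules carries
the $\Q$-vector space $\Hdg^r(M)$ onto $\Hdg^r(A)$.
\item[(ii)] There is a smallest reductive $\Q$-subgroup $G^*$ of $\GL(V)$
containing $\MT(M)$, and it is generated by $\MT(M)$ and $\exp(\Q N')$.
There is a $\Q$-linear isomorphism $\theta:V\to H_1(A,\Q)$ such that
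$$\MT(A)=\theta\,G^*\theta^{-1}\quad\text{and}\quad
\kappa^{-1}\theta\in G^*(\Af).$$
\end{enumerate}
\end{thm}

\begin{proof}
If $Y=0$ then $M=A$, and there is nothing to prove. The assertions are
unaffected by isogenies and by finite extensions of $k$, so we may suppose
that $A$ is principally polarized and $Y\neq0$. The first sentence of (ii)
is then contained in Proposition \ref{orbit}. Put $G=\MT(A)$.

We first show that $\dim G^*\le\dim G$. Fix $n\ge3$ and a prime $\ell$
invertible in $\cO$. Consider the points $\eta_n(\zeta\varpi_n)$, where
$\zeta$ runs through the roots of unity of $\ell$-power order. Their
underlying abelian varieties $A_{\zeta^n}$ are isogenous to $A$, so these
points are defined over $\Omega$. By Lemma \ref{closure}(i) they are
Zariski dense in $Z_n$, and hence in $Z_n\otimes\C$. By Lemmas \ref{hecke}
and \ref{inertia}, each $A_{\zeta^n}$ is obtained from $A$ by moving the
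lattice $H_1(A,\Z)$ by an element of $(G\cap\Sp)(\Q_\ell)$. By Theorem
\ref{closed}(ii), every point of $Z_n(\C)$ therefore has Mumford--Tate
group of dimension at most $\dim G$. By Lemma \ref{closure}(ii) this
applies to $[h_z]_n$ with $z$ generic, which gives the inequality.

The $h_z$ form a connected family of homomorphisms from the Deligne torus
to $G^*_\R$. They therefore lie in a single conjugacy class $X^+$ under
the identity component of $G^*(\R)$. By Theorem \ref{closed}(i) and Lemma
\ref{closure}(ii), every point of $Z_n(\C)$ has the form $[h']_n$ with
$h'\in X^+$. By Lemma \ref{closure}(i), this holds for the
$\Omega$-point $\eta_n(\varpi_n)$. Thus for each $n\ge3$ there is a
symplectic isomorphism
$$\theta_n:L\to H_1(A,\Z),\qquad \theta_n\equiv\kappa\pmod n,$$
which carries some $h'\in X^+$ to the Hodge structure of $A$. Hence
$G\subseteq\theta_nG^*\theta_n^{-1}$. Since $G^*$ is connected and
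$\dim G^*\le\dim G$, we have $G=\theta_nG^*\theta_n^{-1}$. By Proposition
\ref{orbit}, $\theta_n$ carries $\Hdg^r(M)$ onto $\Hdg^r(A)$.

Let $\alpha\in\Hdg^r(M)\cap L^{\otimes2r}$. The $\theta_n(\alpha)$ are
integral Hodge classes of $A$, all of the same length for a definite form.
So they lie in a finite set $\Sigma$. For $n$ sufficiently divisible, no
element of $\Sigma$ different from $\kappa(\alpha)$ is congruent to
$\kappa(\alpha)$ modulo $n$. For such $n$ we get
$\theta_n(\alpha)=\kappa(\alpha)$. Applying this to a basis of $\Hdg^r(M)$
proves (i).

Finally, $G^*\cap\Sp(V,\psi)$ is the stabilizer in $\GL(V)$ of finitely
many Hodge classes. For $n$ sufficiently divisible, $\kappa^{-1}\theta_n$
fixes all of them, and we take $\theta=\theta_n$.
\end{proof}

\begin{cor}
\label{center}
The dimension of the center of $H(A)$ is at most the dimension of the
center of $H(B)$, and hence at most $\dim B$. In particular, if $H(B)$ is
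semisimple, then so is $H(A)$.
\end{cor}

\begin{proof}
We may suppose $Y\ne0$. Unipotent elements have trivial image in the torus
$G^*/[G^*,G^*]$. So this torus is a quotient of $P$, and indeed of the
Mumford--Tate group of $\gr^WV$. The latter group is $\MT(B)$ if $B\ne0$,
and $\Gm$ if $B=0$. Comparing the dimensions of the centers gives the
first inequality. The second holds because $H(B)$ lies in a symplectic
group of rank $\dim B$.
\end{proof}

The case $B=0$ is the main theorem of \cite{SZ}. The bound $\dim B$ is
attained by products of Tate curves and of elliptic curves with complex
multiplication by distinct fields. Theorem \ref{main} also shows that if
$A$ does not have potential good reduction, then $H(A)(\Q)$ contains the
non-trivial unipotent element $\theta\exp(N)\theta^{-1}$. Over number
fields this is Morita's conjecture, proved by other methods in \cite{Lee}
and \cite{MP}.

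\section{The Hodge group in the purely multiplicative case}

Suppose now that $B=0$. Then $u$ is an element of
$\Hom(Y,X_*(T))\otimes k^\times$, the matrix of multiplicative periods.
Write $Y_\Q=Y\otimes\Q$, and identify $X_*(T)\otimes\Q$ with $Y_\Q$ by means
of $b$. Applying a homomorphism $\varphi:k^\times\to\Q$ to $u$ gives an
operator $u_\varphi\in\End(Y_\Q)$. In matrix terms,
$$u_\varphi=\bigl(v(u_{ij})\bigr)^{-1}\bigl(\varphi(u_{ij})\bigr),$$
where $v(\varpi)=1$. We have $u_v=1$. By the symmetry of the periods, all
the $u_\varphi$ are self-adjoint for the positive definite form on $Y$
given by a polarization.

\begin{defn}
A \emph{positive Jordan algebra} on $Y_\Q$ is a $\Q$-subspace
$J\subseteq\End(Y_\Q)$ which contains $1$, is closed under
$(x,x')\mapsto xx'+x'x$, and consists of self-adjoint operators for some
positive definite symmetric form on $Y_\Q$. Let $[J,J]$ be the span of the
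commutators of elements of $J$, and put
$$\h(J)=\left\{\begin{pmatrix}a+d&x\\x'&-a+d\end{pmatrix}:
a,x,x'\in J,\ d\in[J,J]\right\}\subseteq\End(Y_\Q\oplus Y_\Q).$$
We write $J(A)$ for the Jordan algebra generated by the $u_\varphi$.
\end{defn}

Write $\{x,x'\}=xx'+x'x$. The identity
$[[a,a'],x]=\{a,\{a',x\}\}-\{a',\{a,x\}\}$ shows that $[J,J]$ normalizes
$J$, and it follows by matrix multiplication that $\h(J)$ is a Lie algebra.
If $d\in[J,J]$ commutes with $J$, then $\tr(d^2)=0$, so $d=0$ because $d$
is skew-adjoint. Thus $[J,J]$ is the algebra of inner derivations of $J$,
and $\h(J)$ is the classical Tits--Kantor--Koecher algebra of $J$ (see
\cite{Ja}).

\begin{thm}
\label{formula}
Suppose $A$ is an abelian variety over a subfield of $\C$, with purely
multiplicative reduction at a discrete valuation. Then there is a
$\Q$-linear isomorphism $H_1(A,\Q)\cong Y_\Q\oplus Y_\Q$ under which
$$\Lie H(A)=\h(J(A)).$$
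\end{thm}

\begin{proof}
Choose multiplicatively independent $a_1,\dots,a_m\in k^\times\cap\Omega$
and $x_1,\dots,x_m\in\End(Y_\Q)$ such that $u=\sum x_j\otimes a_j$ after
tensoring with $\Q$. The $x_j$ span the same space as the $u_\varphi$.
Write $a_j=e^{2\pi iz_j}$ and $Z=\sum z_jx_j$. The numbers
$1,z_1,\dots,z_m$ are linearly independent over $\Q$. The map
\begin{equation}
\label{split}
(y,y')\longmapsto(y,2\pi i(Zy+y'))
\end{equation}
identifies $Y_\Q\oplus Y_\Q$ with $V$. Put
$$e^-(x)=\begin{pmatrix}0&0\\x&0\end{pmatrix},\qquad
e^+(x)=\begin{pmatrix}0&x\\0&0\end{pmatrix},\qquad
\delta=\begin{pmatrix}0&0\\0&-1\end{pmatrix}.$$
Then $N=e^-(1)$, $W_{-2}=0\oplus Y_\Q$, and $F^0=\{(y,-Zy)\}$.

We claim that
\begin{equation}
\label{lieP}
\Lie P=\Q\delta+\textstyle\sum_j\Q\,e^-(x_j).
\end{equation}
The grading of $V_\C$ with $F^0$ in degree $0$ and $W_{-2}$ in degree $-1$
is the canonical grading of a mixed Hodge structure of Tate type. It is
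therefore given by a cocharacter $\mu$ of $P_\C$, whose derivative is
$\delta-\sum z_je^-(x_j)$. By the linear independence of
$1,z_1,\dots,z_m$, the left side of (\ref{lieP}) contains the right side.
The right side is the Lie algebra of a connected algebraic group $P_0$
through which $\mu$ factors. A $P_0$-stable rational subspace of a sum of
tensor spaces is graded by $\mu$, so it is a mixed Hodge substructure. By
Chevalley's theorem $P\subseteq P_0$, and the claim follows.

We may now take $w$ to be diagonal, so that $N'=e^+(1)$. Let $\mathfrak g$
be the Lie algebra generated by $e^+(1)$ and the $e^-(x_j)$. It contains
$[e^+(1),e^-(1)]=1+2\delta$. Hence $\Lie G^*=\Q\oplus\mathfrak g$, and
Theorem \ref{main} identifies $\Lie H(A)$ with $\mathfrak g$. Let
$J=J(A)$. Clearly $\mathfrak g\subseteq\h(J)$. The relation
$$[e^-(x),[e^-(x'),e^+(1)]]=-e^-(\{x,x'\})$$
shows that $e^-(J)\subseteq\mathfrak g$. The relations
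$$[[e^-(x),e^+(1)],e^+(1)]=-2e^+(x),\qquad
[e^+(x),e^-(x')]=\diag(xx',-x'x)$$
then show that $\mathfrak g=\h(J)$.
\end{proof}

\begin{ex}
If the periods $u_{ij}$ generate a subgroup of $k^\times$ of rank at most
$2$, then $J(A)=\Q[x]$ for one self-adjoint operator $x$. This is a product
$K$ of totally real fields, and $H(A)=\Res_{K/\Q}\SL_2$. At the other
extreme, $H(A)$ is the whole symplectic group if and only if the
$u_\varphi$ generate the Jordan algebra of all self-adjoint operators.
\end{ex}

\begin{cor}
\label{list}
Under the hypotheses of Theorem \ref{formula}, every simple factor of
$\Lie H(A)\otimes\R$ appears in the middle column of the table below. Each
irreducible constituent of $H_1(A,\R)$ is acted on by exactly one simple
factor, through the standard representation in the first three rows and
through a spin or half-spin representation in the last.
$$\begin{array}{l|l|l}
\text{simple factor of }J(A)\otimes\R&\text{Lie algebra}&
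\text{irreducible constituents of }Y\otimes\R\\ \hline
\Sym_r(\R),\ r\ge1&\mathfrak{sp}(2r,\R)&\R^r\\
\Herm_r(\C),\ r\ge2&\mathfrak{su}(r,r)&\C^r\\
\Herm_r(\mathbf H),\ r\ge3&\mathfrak{so}^*(4r)&\mathbf H^r\\
\text{spin factor of dimension }m\ge5&\mathfrak{so}(2,m)&
\text{Clifford modules, }\dim_\R\ge8
\end{array}$$
\end{cor}

\begin{proof}
The Jordan algebra $J(A)\otimes\R$ is formally real, so it is a direct sum
of simple ideals. Their identity elements are orthogonal projections.
These decompose $Y\otimes\R$, and $\h(J(A))\otimes\R$ decomposes
accordingly. By the theorem of Jordan, von Neumann and Wigner, the first
column lists the simple formally real Jordan algebras, apart from the
exceptional one, which does not embed in an associative algebra. The other
columns give their Tits--Kantor--Koecher algebras and the simple modules
over their unital associative envelopes (see \cite{FK} and \cite{Ja}).
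\end{proof}

\begin{thm}
\label{converse}
Suppose $J$ is a positive Jordan algebra on a $\Q$-vector space $Y_\Q$ of
dimension $g\ge1$, and $p$ is a prime number. Then there is an abelian
variety over a number field contained in $\C$, with purely multiplicative
reduction at a place above $p$, whose Hodge group has Lie algebra $\h(J)$
under some identification of its rational first homology with
$Y_\Q\oplus Y_\Q$.
\end{thm}

\begin{proof}
Let $\beta$ be a positive definite form for which $J$ is self-adjoint, and
let $x_1=1,x_2,\dots,x_m$ be a basis of $J$. Choose a lattice $Y$ on which
all the forms $\beta(x_jy,y')$ are integral. Let $p_1=p,p_2,\dots,p_m$ be
distinct primes, and define $u:Y\to\Hom(Y,\Q_p^\times)$ by
$$u(y)(y')=\prod_jp_j^{\beta(x_jy,y')}.$$
This pairing is symmetric and its valuation is positive definite. So
$A=\Hom(Y,\Gm)/u(Y)$ is an abelian variety over $\Q_p$, and $J(A)=J$. It is
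defined over a finitely generated field $F_0\subseteq\Q_p$, which we embed
in $\C$. By Theorem \ref{formula}, $\Lie H(A)=\h(J)$.

To reach a number field we use a specialization argument due to Serre (see
\S10.6 of \cite{Se}, and \cite{No}). Spread $A$ out to a polarized abelian
scheme over a variety $S/\Q$ with function field $F_0$, such that $S$ is
finite \'etale over an open subset $U$ of an affine space. Fix a prime
$\ell\ne p$. The image $\Gamma$ of $\pi_1(S)$ in $\GL(T_\ell(A))$ is a
compact $\ell$-adic Lie group. By Serre's theorem, there is a thin subset of
$U(\Q)$ such that $A_s$ has $\ell$-adic Galois image $\Gamma$ whenever $s$
lies over a rational point outside it. The complement of a thin set is
dense in $U(\Q_p)$. So we can find such an $s$, with residue field a number
field $F\subseteq\Q_p$, arbitrarily close to the point of $S(\Q_p)$ which
defines $A$.

Choose $\sigma$ in the inertia group of $\Q_p$ which acts on $T_\ell(A)$
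unipotently, with $\sigma-1$ of rank $g$. Given $j$, Krasner's lemma shows
that $A_s[\ell^j]$ and $A[\ell^j]$ are isomorphic Galois modules over
$\Q_p$ if $s$ is close enough. The action of $\sigma$ on $T_\ell(A_s)$ is
quasi-unipotent, and the quasi-unipotent elements of $\GL_{2g}(\Z_\ell)$
have only finitely many characteristic polynomials. Taking $j$ large, we
see that $\sigma$ is unipotent on $T_\ell(A_s)$ and that some $g\times g$
minor of $\sigma-1$ is non-zero. Then $\sigma^e-1$ has rank at least $g$
for all $e\ge1$. Hence $A_s$ has purely multiplicative reduction above $p$
over a finite extension of $F$.

Embed $F$ in $\C$ so that $s$ lies on the same connected component of
$S(\C)$ as the point which defines $A$. At both points the Galois image is
$\Gamma$. By Theorem \ref{absolute}, a Hodge class at either point is
therefore fixed by a subgroup of finite index in the monodromy group. By
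the theorem of the fixed part, it remains a Hodge class under parallel
transport. So parallel transport identifies $H(A)$ with $H(A_s)$.
\end{proof}

\section{Hodge classes, Tate classes, and algebraic cycles}
\label{classes}

Suppose $k$ is a finite extension of $\Q_p$ and $A$ has purely
multiplicative reduction. The weight filtration on
$V_p(A)=T_p(A)\otimes\Q_p$ has graded pieces $Y\otimes\Q_p$ and
$X_*(T)\otimes\Q_p(1)$. The graded piece of weight zero of
$V_p(A)^{\otimes2r}(-r)$ is therefore a sum of copies of
$Y^{\otimes r}\otimes X_*(T)^{\otimes r}\otimes\Q_p$, and has a canonical
$\Q$-structure.

A \emph{local Tate class} is an element of $V_p(A)^{\otimes2r}(-r)$ fixed
by an open subgroup of $\Gal(\bar k/k)$. The Galois group acts on the other
graded pieces by non-zero powers of the cyclotomic character $\chi$. Hence
a local Tate class lies in $W_0$ and is determined by its image in
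$\gr_0^W$, which we call its \emph{leading term}.

\begin{thm}
\label{tate}
An element of $V_p(A)^{\otimes2r}(-r)$ is a Hodge class of $A$ if and only
if it is a local Tate class with rational leading term.
\end{thm}

\begin{proof}
We use the notation of the proof of Theorem \ref{formula}. By Theorem
\ref{main}(i) and (\ref{lieP}), the Hodge classes of $A$ correspond under
$\kappa$ and (\ref{split}) to the tensors in
$(Y_\Q\oplus Y_\Q)^{\otimes2r}$ which have bidegree $(r,r)$ and are killed
by all the $e^-(x_j)$. In the same coordinates, $\sigma\in\Gal(\bar k/k)$
acts on $V_p(A)$ by
$$\exp\Bigl(\sum_jc_j(\sigma)e^-(x_j)\Bigr)\cdot\diag(1,\chi(\sigma)),$$
where $c_j$ is a Kummer cocycle of $a_j$. So Hodge classes are local Tate
classes with rational leading term.

Conversely, let $\alpha=\alpha_0+\alpha_1+\cdots$ be fixed by
$\Gal(\bar k/k')$, where $k'/k$ is finite, $\alpha_i$ has bidegree
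$(r-i,r+i)$, and $\alpha_0$ is rational. Invariance in bidegree
$(r-1,r+1)$ gives
$$\sum_jc_j(\sigma)\,e^-(x_j)\alpha_0=(1-\chi(\sigma))\alpha_1.$$
Hence, for every rational linear form $\lambda$, the class of
$\sum_j\lambda(e^-(x_j)\alpha_0)c_j$ in $H^1(k',\Q_p(1))$ is zero. Its
coefficients are rational, the $a_j$ are multiplicatively independent, and
the Kummer map $k'^\times\otimes\Q\to H^1(k',\Q_p(1))$ is injective.
Therefore $e^-(x_j)\alpha_0=0$ for all $j$, and $\alpha_0$ is a Hodge
class. The local Tate classes $\alpha$ and $\alpha_0$ have the same leading
term, so they are equal.
\end{proof}

Gregory and Liedtke \cite{GL} showed that local Tate classes need not be
$\Q_p$-linear combinations of Hodge classes, even on abelian surfaces. The
rationality condition is therefore essential.

\begin{cor}
\label{mtc}
Suppose $A$ is an abelian variety over a number field $F\subseteq\C$, with
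purely multiplicative reduction at a place above $p$. Then the following
are equivalent:
\begin{enumerate}
\item[(i)] the Mumford--Tate conjecture holds for $A$ at $p$,
\item[(ii)] for every $r$, the leading terms of the classes in
$V_p(A)^{\otimes2r}(-r)$ fixed by open subgroups of $\Gal(\bar F/F)$ form a
subspace defined over $\Q$.
\end{enumerate}
\end{cor}

\begin{proof}
The identity component of the Zariski closure of the Galois image is
reductive \cite{Fa} and contains the scalars \cite{Bo}. So (i) holds if and
only if the classes in (ii) are spanned by Hodge classes. Now apply Theorem
\ref{tate}.
\end{proof}

Markman proved that the Weil classes are algebraic on abelian fourfolds of
Weil type, and on abelian sixfolds of Weil type with discriminant $-1$, for
any imaginary quadratic field (Theorem 1.5.1 and the proof of Corollary
1.6.1 of \cite{Ma}). Powers of such varieties are treated in \cite{OA}.
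Theorem \ref{formula} shows that in small dimensions no further cycles are
needed.

\begin{thm}
\label{hc}
Suppose $A$ is an abelian variety over a subfield of $\C$, with purely
multiplicative reduction at a discrete valuation. If every simple factor of
$A_\C$ has dimension at most $7$, then the Hodge conjecture holds for all
powers of $A_\C$.
\end{thm}

\begin{proof}
The powers of $A$ satisfy the same hypotheses, so it suffices to treat $A$.
Let $J=J(A)$. The commutant of $\h(J)$ is the commutant of $J$ in
$\End(Y_\Q)$, acting diagonally. By Theorem \ref{formula}, the simple
factors of $A_\C$ therefore correspond to the irreducible $J$-submodules
$Y'$ of $Y_\Q$, and have dimension $\dim Y'$.

Write $J=\bigoplus J_i$ with $J_i$ simple, so that
$\h(J)=\bigoplus\h(J_i)$. The center $K_i$ of $J_i$ is a totally real field,
and $J_i\otimes\R$ is a sum of $[K_i:\Q]$ simple algebras of the same type.
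Each $J_i$ acts faithfully on some $Y'$, and $\dim Y'\le7$. The table in
Corollary \ref{list} leaves two cases.

In the first case, $J_i\otimes\R$ is a sum of copies of $\Sym_r(\R)$. Then
$\h(J_i)\otimes\C$ is a sum of symplectic algebras, each acting by copies of
its standard representation.

In the second case, $K_i=\Q$ and $J_i\otimes\R=\Herm_r(\C)$ with $r=2$ or
$3$. Then $Y'$ is unique up to isomorphism, it has dimension $2r$, and its
commutant is an imaginary quadratic field $K$. For the corresponding simple
factor $A_i$ we have $\h(J_i)\otimes\C=\mathfrak{sl}(U)$ and
$H^1(A_i,\C)=U\oplus U^*$, where $U$ and $U^*$ are the eigenspaces of $K$.
The subspace $0\oplus Y'$ of $H_1(A_i,\Q)$ is $K$-stable. It is Lagrangian
for any polarization, since it is an eigenspace of
$\diag(1,-1)\in\Lie H(A_i)$. Hence the associated Hermitian form over $K$ is
hyperbolic, and $A_i$ is of Weil type with discriminant $(-1)^r$. By
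Markman's theorem, $\det U$ and $\det U^*$ lie in the span of the algebraic
classes.

By the first fundamental theorem of invariant theory for $\Sp$ and $\SL$,
the algebra of $\h(J)$-invariants in $H^*(A,\C)$ is generated by its
elements of degree $2$ and by the spaces
$$\det U\otimes\Sym^{2r}(\C^e),\qquad\det U^*\otimes\Sym^{2r}(\C^e)$$
attached to the $A_i$ of the second case, where $e$ is the multiplicity of
$A_i$ in $A_\C$. The invariants of degree $2$ are spanned by divisor
classes. The space $\Hom(A_\C,A_i)\otimes\Q=K^e$ is Zariski dense in $\C^e$,
so the $2r$-th powers of its elements span $\Sym^{2r}(\C^e)$. Therefore the
displayed spaces are spanned by pullbacks of $\det U$ and $\det U^*$ under
homomorphisms $A_\C\to A_i$. Thus the algebraic classes span the Hodge
classes over $\C$, and hence over $\Q$.
\end{proof}

\end{document}
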